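\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\def\k{\Bbbk}
\newcommand{\one}{\mathbf 1}
\newcommand{\NB}{\mathfrak B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\bi}{\mathbf i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\YD}[1]{{}^{#1}_{#1}\mathcal{YD}}
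\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cot}{Cotor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Hopf algebras over semisimple Hopf algebras]{Finite dimensional Hopf algebras over semisimple Hopf algebras: generation in degree one, liftings and cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16T05, 18M15, 16E40, 32S35}
\thanks{\textit{Keywords:} Nichols algebra; lifting method; Suzuki algebra; fusion category; Hodge module.}

\begin{abstract}
Let $\cA$ be a finite dimensional complex Hopf algebra whose coradical $H$ is a Hopf subalgebra, for instance a Suzuki algebra. We prove that $\cA$ is generated in degree one and is a $2$-cocycle deformation of a bosonized Nichols algebra $\NB(V)\#H$. We also prove that $\cA$, its dual and its Drinfeld double have finitely generated cohomology. More generally, every connected Hopf algebra in a braided fusion category is a Nichols algebra, which gives the generation conjecture for pointed finite tensor categories. No classification of Nichols algebras is used. The main step is to show, by Hodge theory, that the double of a finite Nichols algebra has no cohomology in odd degrees.
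\end{abstract}
\maketitle

\section{Introduction}

The base field is $\k=\mathbb C$. A Hopf algebra \emph{over} a semisimple Hopf algebra $H$ is a Hopf algebra whose coradical is a Hopf subalgebra isomorphic to $H$. Shi \cite{Shi20} studied Nichols algebras over the Suzuki algebras $A_{Nn}^{\mu\lambda}$ as a first step towards the case $H=A_{Nn}^{\mu\lambda}$ of the following problem.

\begin{problem}\label{Problem}
Describe all finite dimensional Hopf algebras over a given semisimple Hopf algebra $H$.
\end{problem}

If $\cA$ is such a Hopf algebra, then $\gr\cA\simeq R\#H$ for a connected graded Hopf algebra $R$ in $\YD H$, called the diagram. The \emph{lifting method} \cite{AS98} has three steps: find the $V$ with $\dim\NB(V)<\infty$, prove that $R$ is one of these Nichols algebras, and recover $\cA$ from $\gr\cA$. For group algebras the second step is a conjecture of Andruskiewitsch and Schneider \cite[Conjecture 5.7]{AS02}. Angiono \cite{Ang} proved it for abelian groups, and in that case all liftings are cocycle deformations \cite{AGI}. Other results concern groups of odd order \cite{AHV}, particular braidings over non-abelian groups \cite{AG}, duals of certain dihedral groups \cite{FGM} and the Kac-Paljutkin algebra \cite{Shi19}. For braided fusion categories, Meir \cite{Meir} reduced the second step to the rigidity of finite Nichols algebras; see also \cite{AKM,Li}. Angiono, Ardizzoni and Menini \cite{AAM} gave a cohomological criterion for the third step.

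There are three reasons to treat all $H$ at once. Firstly, the case-by-case proofs start from a list of Nichols algebras and their relations, and for most $H$ no list is available. Secondly, braidings of non-group type occur already over the Suzuki algebras, so arguments with groups do not suffice. Thirdly, an argument that uses only the braided category also applies to coquasi-Hopf algebras. Our main result is the following.

\begin{theorem}\label{MainHopf}
Let $H$ be a semisimple Hopf algebra, let $\cA$ be a finite dimensional Hopf algebra over $H$, and let $V\in\YD H$ be the degree one part of its diagram.
\begin{enumerate}
\item $\gr\cA\simeq\NB(V)\#H$.
\item $\cA$ is a $2$-cocycle deformation of $\NB(V)\#H$.
\item $\cA$, $\cA^*$ and $D(\cA)$ have finitely generated cohomology, and $\Ext^n_{D(\cA)}(\k,\k)=0$ for odd $n$.
\end{enumerate}
\end{theorem}

Finitely generated cohomology means that $\Ext^*(\one,\one)$ is a finitely generated algebra and that $\Ext^*(\one,M)$ is a finitely generated module over it for every $M$ of finite length. Thus (3) is the conjecture of Etingof and Ostrik \cite{EO04} for complex Hopf algebras with the Chevalley or the dual Chevalley property. Pointed Hopf algebras over abelian groups were studied in \cite{AAPW}.

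We deduce Theorem \ref{MainHopf} from a categorical statement. A Nichols algebra of an object of $\cC$ is \emph{finite} if it is itself an object of $\cC$.

\begin{theorem}\label{MainCat}
Let $\cC$ be a braided fusion category.
\begin{enumerate}
\item Let $B=\NB(V)$ be finite. The category of Yetter-Drinfeld modules over $B$ in $\cC$ has finitely generated cohomology, and in it $\Ext^n(\one,\one)=0$ for odd $n$.
\item For such $B$, $\Hom_\cC\big(\Tor_i^B(\one,\one),\Cot^j_B(\one,\one)\big)=0$ whenever $i+j$ is odd.
\item Every connected Hopf algebra in $\cC$ is the Nichols algebra of its primitive part.
\end{enumerate}
\end{theorem}

Part (3) implies that every pointed finite tensor category over $\k$ is tensor generated by objects of length at most two (Corollary \ref{Pointed}). This is \cite[Conjecture 5.11.10]{EGNO}; see \cite{HLYY} for abelian groups.

Here is the plan of the proof. Kapranov and Schechtman \cite{KS1}, extending \cite{BFS}, identified Nichols algebras with intersection complexes on configuration spaces. By a theorem of Godfard \cite{Go1,Go2}, Hodge theory applies to these complexes. We draw two conclusions from this. The first concerns Jantzen filtrations. It follows the method of Beilinson and Bernstein \cite{BB} and the contraction argument of Springer \cite{Spr}. As for quasi-hereditary algebras \cite{ADL}, it implies that the Ext algebra $E$ of the simple Yetter-Drinfeld modules has finite global dimension. The second says that negligible morphisms between tensor products of simple modules are invisible in the cohomology of $B$. Together with Deligne's theorem \cite{Del}, it reduces finite generation to classical invariant theory. A trace argument of Lenzing \cite{Len} then kills the odd cohomology.

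Theorem \ref{MainHopf} reduces Problem \ref{Problem}, over the Suzuki algebras as over any other $H$, to the following problem, which we do not address.

\begin{problem}
For a given $H$, list the $V$ with $\dim\NB(V)<\infty$, and the isomorphism classes of cocycle deformations of each $\NB(V)\#H$.
\end{problem}

Section 2 introduces the Yetter-Drinfeld modules over a Nichols algebra. Section 3 proves the two conclusions mentioned above. Section 4 is algebraic and proves the theorems. The proofs of two statements about perverse sheaves are in the appendix.

\section{The Nichols algebra $B$ and its Yetter-Drinfeld modules}

Let $\cC$ be a braided fusion category and let $V=V_1\oplus\dots\oplus V_r\ne0$, with $V_i$ simple. Until Section \ref{SecHopf} we assume that $B=\NB(V)$ is finite. It is graded by $\mathbb N^r$, with $\deg V_i=\alpha_i$, and by the total degree.

Let $\cZ$ be the category of left Yetter-Drinfeld modules over $B$ in $\cC$ \cite{Bes}. It is a finite braided tensor category, and $\cZ\simeq\YD{B\#H}$ if $\cC=\YD H$. Let $\cO$ be the category of $\mathbb Z$-graded objects of $\cZ$. For graded objects, $\Ext_\cZ$ is the sum of the $\Ext_\cO$ over all shifts of the grading. For $M\in\cZ$ we write
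\[
\Tor_i(M)=\Tor_i^B(\one,M),\qquad \Cot^j(M)=\Cot_B^j(\one,M).
\]
These objects of $\cC$ are computed by the bar and cobar complexes. In particular $\Tor_0(M)=M/B^+M$, and $\Cot^0(M)$ is the object of coinvariants. Both are non-zero if $M\neq0$.

The forgetful functor from $\cZ$ to $B$-comodules has an exact left adjoint $\Delta$. The forgetful functor to $B$-modules has an exact right adjoint $\nabla$; this is the construction of Radford used in \cite{Shi20}. We apply them to objects $U\in\cC$ with trivial action and coaction. Then $\Delta(U)=B\otimes U$ is a free module, $\nabla(U)=B\otimes U$ is a cofree comodule, and
\begin{equation}\label{Adj}
\begin{aligned}
\Ext^i_\cZ(M,\nabla(U))&=\Ext_B^i(M,U)=\Hom_\cC(\Tor_i(M),U),\\
\Ext^j_\cZ(\Delta(U),M)&=\Hom_\cC(U,\Cot^j(M)).
\end{aligned}
\end{equation}
So $\Ext^*_\cZ(\Delta(U),\nabla(U'))=\Hom_\cC(U,U')$, in degree zero. Let $\sigma_U:\Delta(U)\to\nabla(U)$ correspond to $\id_U$, and let $L(U)$ be its image. Explicitly, $\sigma_U$ sends $x\otimes u$ to $x_{(1)}S(x_{(2)})\otimes u$, with the double braiding of $x_{(2)}$ and $u$ inserted.

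\begin{proposition}\label{Simples}
The simple objects of $\cZ$ are the $L(U)$ with $U$ simple. For every $U$ we have $\NB(V\oplus U)\simeq\NB(L(U))\#B$.
\end{proposition}

\begin{proof}
The module $L(U)$ is generated by $U$, and $\Cot^0(L(U))=U$. So it is simple if $U$ is. Every simple object has non-zero coinvariants, hence is a quotient of some $\Delta(U)$ with $U$ simple. A proper subobject of this $\Delta(U)$ lies in $B^+\otimes U$, so $\sigma_U$ kills it by \eqref{Adj}. Finally, $\NB(L(U))\#B$ is generated by $V\oplus U$. Its primitives of positive degree in $L(U)$ are the coinvariant primitives of $\NB(L(U))$, and these form $U$.
\end{proof}

\begin{remark}\label{Symmetry}
In the opposite category $\cC^{\mathrm{op}}$, the object $B$ is again the Nichols algebra of $V$, with product and coproduct exchanged. Its Yetter-Drinfeld category is $\cZ^{\mathrm{op}}$. So each result below has a dual, in which $\Delta$ and $\nabla$ change places.
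\end{remark}

\section{Yetter-Drinfeld modules and perverse sheaves}

\subsection{The sheaves of a graded bialgebra}\label{SecSheaves}
Let $I$ consist of the colours $1,\dots,r$ of $V$ and of $k\geq1$ \emph{extra colours}. Let $\cV$ be the category of $\mathbb Z^I$-graded objects of $\cC$ with a degree preserving action of $\mathbb Z^I$. Its braiding is that of $\cC$ composed with the action of the degree of the first factor on the second. This allows us to rescale the braiding between two colours. The action on $V$ is always trivial. The definitions of $\Delta$, $\nabla$, $L$ and the last assertion of Proposition \ref{Simples} are valid in $\cV$.

Let $A$ be a bialgebra with components $A_\beta\in\cV$ of degree $\beta\in\mathbb N^I$ and $A_0=\one$. Let $D_\gamma(A)$ be the diagram in $\cC$ formed by the objects
\[
A_{\beta_1}\otimes\dots\otimes A_{\beta_p},\qquad \beta_1+\dots+\beta_p=\gamma,\quad\beta_j\ne0,
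\]
and the products, coproducts and braidings between them. Put $X_\gamma=\prod_{i\in I}\Sym^{\gamma_i}(\mathbb C)$, stratified by the coincidences of points. A perverse sheaf with values in $\cC$ is a family of ordinary perverse sheaves, indexed by the simple objects of $\cC$. The following is the coloured form of the theorems of Kapranov and Schechtman; see Section \ref{AppKS}.

\begin{proposition}\label{KS}
There are perverse sheaves $\cF_\gamma(A)$ on $X_\gamma$, with values in $\cC$ and functorial in $A$, such that:
\begin{enumerate}
\item $\cF_\gamma(A)$ depends additively and exactly on $D_\gamma(A)$.
\item Every morphism $\cF_\gamma(A)\to\cF_\gamma(A')$ induces a morphism $D_\gamma(A)\to D_\gamma(A')$. This respects composition, and gives the obvious morphism for a map of bialgebras.
\item The stalk at the origin satisfies $H^{-i}(\cF_\gamma(A))_0=\Tor_i^A(\one,\one)_\gamma$, naturally in $A$.
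\item If $W=\bigoplus_{i\in I}W_i$, with $W_i$ of colour $i$, then $\cF_\gamma(\NB(W))$ is the intersection complex of the local system given by the braid action on $\bigotimes_iW_i^{\otimes\gamma_i}$, twisted by the sign.
\end{enumerate}
\end{proposition}

From now on $\gamma$ has degree one in each extra colour. Let $M$ be an $\mathbb N^I$-graded Yetter-Drinfeld module over $B$ in $\cV$, also of degree one in each extra colour. We put
\[
\Phi_\gamma(M)=\cF_\gamma(T(M)\#B).
\]
The action of the extra colours on $M$ does not enter $D_\gamma(T(M)\#B)$, so we disregard it. The functor $\Phi_\gamma$ is exact. In degree $\gamma$, the bar complex of $T(M)\#B$ is a shift of the two-sided bar complex of the $B$-bimodule $M\otimes B$. Hence
\begin{equation}\label{Stalk}
H^{-i-1}(\Phi_\gamma(M))_0=\Tor_i(M)_\gamma .
\end{equation}

Let the extra colours be carried by simple objects $U_1,\dots,U_k$ of $\cC$, on which the extra colours act by roots of unity. Put $J_a=\k[s]/(s^a)$ and
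\[
W_a=V\oplus U_1\oplus\dots\oplus U_{k-1}\oplus(U_k\otimes J_a).
\]
Choose some colours other than that of $U_k$, and let them act on $U_k\otimes J_a$ with an additional factor $1+s$. Put $\mathcal I_a=\cF_\gamma(\NB(W_a))$. The next lemma is our only use of Hodge theory. It is proved in Section \ref{AppHodge}.

\begin{lemma}\label{Hodge}
For $a\gg b\gg0$ let $\Psi=\ker(\mathcal I_a/s^b\mathcal I_a\to\mathcal I_b)$. For $i\geq1$ let $\Psi^i=\ker s\cap\im s^{i-1}\subset\Psi$.
\begin{enumerate}
\item $\Psi^i/\Psi^{i+1}$ is semisimple, and $\Psi^{i+1}\to\Psi^i$ is zero on the cohomology of the stalks at the origin.
\item If $\mathcal G\subset\Psi^1$ and $\mathcal G\cap\Psi^2=0$, then $\mathcal G$ is a direct summand of $\Psi$.
\end{enumerate}
\end{lemma}

\begin{remark}\label{Kernels}
Let $\sigma$ be an injective endomorphism of $Y\otimes\k[[s]]$, with $Y$ of finite length, and let $K_a$ be its kernel on $Y\otimes J_a$. By the snake lemma, $K_b\simeq\operatorname{coker}\sigma$ for $b\gg0$, and $K_a\to K_b$ is zero for $a\gg b$. We use this to compute $\Psi$.
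\end{remark}

\subsection{The modules $\Delta(U)$}

\begin{proposition}\label{Jantzen}
Let $U$ be simple. There is a finite graded filtration $\Delta(U)=\Delta^0\supset\Delta^1\supset\cdots$ with $\Delta^0/\Delta^1=L(U)$, such that each $\Delta^i/\Delta^{i+1}$ is semisimple and each map $\Tor_*(\Delta^{i+1})\to\Tor_*(\Delta^i)$ is zero.
\end{proposition}

\begin{proof}
Take $k=1$ and $U_1=U$, and let all colours of $V$ act on $U\otimes J_a$ by $t=1+s$. In the formula for $\sigma$, the double braiding acquires the factor $t^{\deg x_{(2)}}$. So $\sigma$ is a polynomial in $t$ with constant term $\id$, and it is injective over $\k[[s]]$. Let $K_a$ be as in Remark \ref{Kernels}. By Proposition \ref{Simples}, $\mathcal I_a=\Phi_\gamma(\Delta(U\otimes J_a)/K_a)$. Therefore $\Psi=\Phi_\gamma(K_b)$.

Multiplication by $s^{b-1}$ identifies $K_1=\ker\sigma_U$ with the kernel of $s$ on $K_b$. For $i\geq1$ let $\Delta^i\subset K_1$ correspond to $\ker s\cap\im s^{i-1}$. Then $\Phi_\gamma(\Delta^i)=\Psi^i$. The assertion about $\Tor$ follows from \eqref{Stalk} and Lemma \ref{Hodge} for $i\geq1$. For $i=0$ it holds because $\Delta(U)$ is free and $\Delta^1\subset B^+\otimes U$.

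Let $Q=\Delta^i/\Delta^{i+1}$ with $i\geq1$. All $\Phi_\gamma(Q)$ are semisimple. By Proposition \ref{KS}(2), every short exact sequence of graded subquotients of $Q$ gives split sequences of diagrams. In degree $\gamma$, the primitives of $T(M)\#B$ are $\Cot^0(M)_\gamma$ and the indecomposables are $\Tor_0(M)_\gamma$. So $\Cot^0$ and $\Tor_0$ are exact on these sequences.

If $Q'\subset Q$ is generated by $\Cot^0(Q)$, we get $\Cot^0(Q/Q')=0$, so $Q'=Q$. Thus $Q$ is a sum of non-zero graded quotients $Q''$ of modules $\Delta(U')$ with $U'$ simple. Since $\Tor_0(Q'')=\Tor_0(L(U'))$, the kernel of $Q''\to L(U')$ has $\Tor_0=0$. So this kernel is zero and $Q$ is semisimple.
\end{proof}

\subsection{Tensor products of simple Yetter-Drinfeld modules}
A morphism $\Phi_\gamma(M)\to\Phi_\gamma(M')$ need not come from a morphism of modules. The following lemma is a substitute. An object is \emph{transparent} if its double braiding with every object is the identity. The transparent objects form the M\"uger center.

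\begin{lemma}\label{Splitting}
Assume that $V$ generates $\cC$ and that the M\"uger center of $\cC$ is $\mathrm{Vec}$ or $\mathrm{sVec}$. Let $M\in\cZ$ be $\mathbb N^r$-graded, placed in degree one in each extra colour, and let $\psi:\one\to M$ be homogeneous. If every $\Phi_\gamma(\psi)$ is split injective, then so is $\psi$.
\end{lemma}

\begin{proof}
Let $\alpha\in\mathbb N^I$ be the degree of $\psi$, and place $\one$ in this degree. Put $A=T(M)\#B$, $A'=T(\one)\#B$ and $Q=(M/B^+M)_\alpha$. For each $\gamma$ we have a retraction $D_\gamma(A)\to D_\gamma(A')$. For a word $\bi=i_1\cdots i_p$, put $V_\bi=V_{i_1}\otimes\dots\otimes V_{i_p}$. The retraction has a component $V_\bi\otimes A_\alpha\to V_\bi\otimes A'_\alpha=V_\bi$. It kills the products in $A_\alpha$, since $A'_\beta\otimes A'_{\alpha-\beta}=0$ for $\beta\neq0,\alpha$. Summing over the words of length $p$, we obtain
\[
\rho:V^{\otimes p}\otimes Q\longrightarrow V^{\otimes p}
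\]
with the following properties.
\begin{enumerate}
\item[(a)] $\rho(\id\otimes\psi)=\id$.
\item[(b)] $\rho$ commutes with the braids of the first $p$ strands, and is invariant under the pure braids in which only the last strand moves.
\item[(c)] $\rho$ kills $V^{\otimes(p-1)}\otimes\im\delta_i$, where $\delta_i:M_{\alpha+\alpha_i}\to V_i\otimes Q$ is given by the coaction.
\end{enumerate}
To see (c), note that the component $(\alpha,\alpha_i)$ of the coproduct vanishes on $M\subset A$ and is injective on $A'_{\alpha+\alpha_i}$. So the retraction kills $V^{\otimes(p-1)}\otimes M_{\alpha+\alpha_i}$. Now apply the component $(\alpha_i,\alpha)$.

Write $Q=Q_0\oplus Q_1$, where $Q_0$ is the largest transparent subobject. Put $P=\rho(V^{\otimes p}\otimes Q_1)$ and $d=\FP V$. We claim that
\begin{equation}\label{Small}
\FP P=o(d^p)\qquad(p\to\infty).
\end{equation}
Let $Y\subset Q_1$ be simple. Let $C_p$ be the largest quotient of $V^{\otimes p}\otimes Y$ on which the pure braids of (b) act trivially. Choose $i$ with $c_{Y,V_i}c_{V_i,Y}\neq\id$. As $\cC$ is a fusion category, there is a non-zero $e:V_i^{\otimes j}\to\one$ for some $j\geq1$. Since $V_i$ is simple, $e$ embeds the last factor in the dual of the others. Hence
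\[
(e\otimes\id)\big(\id\otimes(c_{Y,V_i}c_{V_i,Y}-\id)\big):V_i^{\otimes j}\otimes Y\to Y
\]
is non-zero, and so surjective. Let $w$ be the braid on $V^{\otimes j}\otimes V^{\otimes p}\otimes Y$ which carries $Y$ in front of the middle $p$ strands, around the $j$-th strand, and back. Then $e\otimes\id$ maps the image of $w-\id$ in $V^{\otimes j}\otimes C_p$ onto $C_p$. This image is zero in the quotient $C_{j+p}$. So $\FP C_{j+p}\leq(d^j-1)\FP C_p$, and \eqref{Small} follows from (b).

If $\cC$ contains a transparent odd line $f$, then $V_i\otimes f\not\simeq V_i$ \cite[Proposition 2.6]{ENO}. So in either case the projection of $\im\delta_i$ to $V_i\otimes Q_0$ has the form $V_i\otimes Y_i$ with $Y_i\subset Q_0$. By (b) and (c), $\rho(V_\bi\otimes Y_i)\subset P$ whenever $i$ occurs in $\bi$. Suppose that the image of $\psi$ in $Q_0$ lies in $\sum_iY_i$. Then (a) gives $V_\bi\subset P$ for every word containing all $r$ letters. Hence $\FP P\geq d^p-r(d-1)^p$, contradicting \eqref{Small}.

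So there is $\varphi:Q\to\one$ which kills $Q_1$ and all $Y_i$, and satisfies $\varphi\psi=\id$. By \eqref{Adj} it defines a homogeneous morphism $M\to\nabla(\one)=B$. Its image is a graded subcomodule with no part of degree one. The coproduct $B_n\to B_{n-1}\otimes B_1$ is injective, so the image is $\one$. This gives a retraction of $\psi$.
\end{proof}

\begin{proposition}\label{Negligible}
Assume that $V$ generates $\cC$. Let $M=L_1\otimes\dots\otimes L_k$ with $L_i=L(U_i)$ simple. If $\psi:\one\to M$ is not split injective, then $\Tor_*(\psi)=0$.
\end{proposition}

\begin{proof}
\emph{Reductions.} Let $\mathrm{Rep}\,G$ be the maximal Tannakian subcategory of the M\"uger center. The de-equivariantization $\cC\to\cC_G$ is a faithful surjective braided tensor functor, and the M\"uger center of $\cC_G$ is $\mathrm{Vec}$ or $\mathrm{sVec}$ \cite[Section 4]{DGNO}. The functor commutes with $\NB$, $L$ and $\Tor$. It keeps $\psi$ non-split, since a retraction can be averaged over $G$. It turns $M$ into a sum of tensor products of simple objects, and all components of a non-split map from $\one$ are non-split. So we may assume the hypotheses of Lemma \ref{Splitting}. We may also assume that $\psi$ is non-zero and homogeneous, so that $k\geq2$.

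Let $\tau$ be the full twist of the $k$ factors of $M$. The quotient of the two Drinfeld isomorphisms $X\to X^{**}$ of $\cZ$ is a natural automorphism $\vartheta$ with
$\vartheta_{X\otimes Y}=(\vartheta_X\otimes\vartheta_Y)(c_{Y,X}c_{X,Y})^2$.
It is a scalar on each $L_i$, so $\tau^2$ is a scalar on $\Hom(\one,M)$. We may therefore assume that $\tau\psi=\lambda\psi$. Double braidings in a finite braided tensor category are quasi-unipotent \cite{Et}, and $\tau$ is a product of commuting ones. So $\lambda$ is a root of unity. Let $M_\lambda$ be the generalized eigenspace of $\tau$ for $\lambda$.

\emph{The module $M_\lambda$ occurs in $\Psi$.} Choose roots of unity $\chi_{ij}$, $1\leq i<j\leq k$, with product $\lambda^{-1}$, and multiply the double braiding of $U_i$ and $U_j$ by $\chi_{ij}$. We require that, for each proper subset of at least two of the $L_i$, the rescaled full twist does not have the eigenvalue $1$. This excludes only finitely many hypersurfaces of the torus coset $\prod\chi_{ij}=\lambda^{-1}$, so it is possible. Let the colour of $U_1$, and no other, act with the factor $1+s$. By Proposition \ref{Simples},
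\[
\NB(W_a)=\NB(\mathbf L_a)\#B,\qquad \mathbf L_a=L_1\oplus\dots\oplus L_{k-1}\oplus(L_k\otimes J_a).
\]

We compare $T(\mathbf L_a)$ with $\NB(\mathbf L_a)$. For any two objects $X$ and $Y$, the part of degree one in $Y$ of $T(X\oplus Y)$ is freely generated over $T(X)$ by the commutators $(\operatorname{ad}X)^m(Y)$. The same holds for $\NB$. In the tensor algebra these commutators form a copy of $X^{\otimes m}\otimes Y$. In the Nichols algebra they form its quotient by the kernel of
\[
(\mathfrak S_m\otimes\id)(1-t_1)\cdots(1-t_m),\qquad t_j=c_m^2c_{m-1}\cdots c_j,
\]
where $\mathfrak S_m$ is the quantum symmetrizer. This is \cite[Proposition 6.5]{HS}, whose proof is a computation in the group algebra of the braid group. The power $t_j^{m-j+1}$ is the full twist of the last $m-j+2$ strands. So $1-t_j$ is invertible when these strands carry a proper subset of the extra colours, each once.

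By induction on the number of colours, $T(\mathbf L_a)\to\NB(\mathbf L_a)$ is bijective in every multilinear degree that omits an extra colour. In the full multilinear degree its kernel $K_a$ is isomorphic to $\ker(1-t_1)$, with $m=k-1$. It follows that $K_a$ is primitive in $T(\mathbf L_a)$, and that
\[
0\to\Phi_\gamma(K_a)\to\cF_\gamma(T(\mathbf L_a)\#B)\to\mathcal I_a\to0
\]
is exact, since it is exact on each entry of the diagrams.

The braid $t_1$ permutes the orderings of $L_1,\dots,L_{k-1}$ in cycles of length $k-1$, and $t_1^{k-1}=\lambda^{-1}(1+s)\tau$. So $1-t_1$ is injective over $\k[[s]]$, and Remark \ref{Kernels} gives $\Psi=\Phi_\gamma(K_b)$. The cycle through $M$ contributes to $K_b$ the direct summand
\[
\ker\big(1-\lambda^{-1}(1+s)\tau:M\otimes J_b\to M\otimes J_b\big)\simeq M_\lambda,
\]
on which $s$ acts as $\lambda\tau^{-1}-1$.

\emph{Conclusion.} We now regard $\psi$ as a non-split map $\one\to K_b$ with $s\psi=0$. If its image met $sK_b$ trivially, then every $\Phi_\gamma(\psi)$ would split by Lemma \ref{Hodge}(2). This contradicts Lemma \ref{Splitting}. So $\psi$ factors through $\ker s\cap\im s$, and $\Tor_*(\psi)=0$ by Lemma \ref{Hodge}(1) and \eqref{Stalk}.
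\end{proof}

\section{Cohomology and Hopf algebras over semisimple Hopf algebras}

Let $E=\bigoplus_{L,L'}\Ext^*_\cZ(L,L')$, where $L$ and $L'$ run over the simple objects. The ring $\sH=\Ext_\cZ^*(\one,\one)\subset E$ is graded commutative. It also acts on all of $E$ through the tensor product, and its even part acts centrally.

\subsection{The Ext algebra of the simple modules}\label{SecExt}
In this subsection $\Ext$ is taken in $\cO$, and $U$ denotes a simple object of $\cC$ placed in some internal degree $|U|$. Let $\widehat E$ be the algebra defined like $E$ from the simple objects of $\cO$. Graded $\widehat E$-modules are the same as bigraded $E$-modules. Consider the left and right modules
\[
N_U=\bigoplus_L\Ext^*(\Delta(U),L),\qquad N'_U=\bigoplus_L\Ext^*(L,\nabla(U)).
\]

Suppose that the cohomology of $X\in D^b(\cO)$ lies in internal degrees $\geq d$. Let $T$ be its part of internal degree $d$, as a complex with zero differential. For $|U|=d$, the cobar and bar complexes give
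\[
\Ext^*(\Delta(U),X)=\Hom^*(U,T),\qquad\Ext^*(X,\nabla(U))=\Hom^*(T,U).
\]
So there is a map $\Delta(T)\to X$ whose cone has cohomology in internal degrees $>d$. Starting from any $X\in D^b(\cO)$, with $X_d=X$ for $d\ll0$, we obtain triangles
\begin{equation}\label{Tower}
\Delta(T_d)\to X_d\to X_{d+1},\qquad \Hom^*(T_d,U)=\Ext^*(X,\nabla(U))\quad(|U|=d),
\end{equation}
where the cohomology of $X_d$ lies in internal degrees $\geq d$.

\begin{lemma}\label{Cells}
The algebra $\widehat E$ is generated in degrees zero and one. Let $F^d$ be the ideal generated by the $\id_{L(U)}$ with $|U|\geq d$. These ideals induce a finite filtration on each $\Ext^n(L,L')$, and as bimodules
\[
F^d/F^{d+1}\simeq\bigoplus_{|U|=d}N_U\otimes N'_U .
\]
\end{lemma}

\begin{proof}
Write $L=\Delta^0/\Delta^1$ as in Proposition \ref{Jantzen}. For $n\geq1$ both maps
\[
\Ext^{n-1}(\Delta^1/\Delta^2,\nabla(U))\to\Ext^{n-1}(\Delta^1,\nabla(U))\to\Ext^n(L,\nabla(U))
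\]
are onto, the first by Proposition \ref{Jantzen} and the second by \eqref{Adj}. By induction, each element of $N'_U$ is the image $\bar y'$ of a sum $y'$ of products of degree one classes ending at $L(U)$. Dually, each element of $N_U$ is the image $\bar y$ of a sum $y$ of such products starting at $L(U)$.

Apply \eqref{Tower} to $X=L$. It gives a map
\[
\Ext^*(X_d,L')\to\Ext^*(\Delta(T_d),L')=\bigoplus_{|U|=d}\Ext^*(\Delta(U),L')\otimes\Ext^*(L,\nabla(U)).
\]
We have $\Ext^*(\Delta(U'),L(U))=0$ for $|U'|<|U|$. So each $y'\in\Ext^*(L,L(U))$ with $|U|=d$ factors uniquely through $X_d$. For $y\in\Ext^*(L(U),L')$, the displayed map sends $yy'$ to $\bar y\otimes\bar y'$. It is therefore onto for every $d$. Hence the $\Ext^*(X_d,L')$ form a decreasing filtration of $\Ext^*(L,L')$, with the stated quotients.

The complex $X_d$ lies in cohomological degrees $\leq0$, and only finitely many simple objects have a non-zero $\Ext^{\leq n}$ to $L'$. So $\Ext^n(X_d,L')=0$ for $d\gg0$. It follows that $\Ext^*(X_d,L')$ is spanned by the products $yy'$ with $|U|\geq d$, where $y$ and $y'$ are products of degree one classes. All assertions follow.
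\end{proof}

\begin{lemma}\label{Gldim}
$\Tor_n^E(E^0,E^0)=0$ for $n\gg0$.
\end{lemma}

\begin{proof}
Choose $m$ such that $\Delta^{m+1}=0$ for every $U$, in Proposition \ref{Jantzen} and in its dual. Fix $U$ and put $G_i=\Delta^i/\Delta^{i+1}$. The extension classes in $\Ext^1(G_i,G_{i+1})$ make the projective modules $P_i=\bigoplus_L\Ext^{*-i}(G_i,L)$ into a complex
\[
0\to P_m\to\dots\to P_0\to N_U\to0.
\]
Filter the $P_i$ by the ideals $F^d$. By Lemma \ref{Cells}, the associated graded complex is
\[
\bigoplus_{U'}N_{U'}\otimes\Ext^{*-\bullet}(G_\bullet,\nabla(U')).
\]
Proposition \ref{Jantzen} gives exact sequences
\[
0\to\Ext^{n-1}(\Delta^{i+1},\nabla(U'))\to\Ext^n(G_i,\nabla(U'))\to\Ext^n(\Delta^i,\nabla(U'))\to0.
\]
So the second tensor factor is a resolution of $\Ext^*(\Delta(U),\nabla(U'))=\Hom(U,U')$. Thus $P_\bullet$ resolves $N_U$. Dually, $N'_U$ has projective dimension at most $m$.

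Let $S'$ and $S$ be simple graded right and left $\widehat E$-modules. Compute $\Tor^{\widehat E}(S',S)$ by the two-sided reduced bar complex of the bimodule $\widehat E$, relative to $\widehat E^0$, and filter this bimodule by the $F^d$. Each degree of the complex is finite dimensional, so the filtration is finite there. The quotients have homology $\bigoplus_{|U|=d}\Tor^{\widehat E}(S',N_U)\otimes\Tor^{\widehat E}(N'_U,S)$. Hence $\Tor_n^{\widehat E}(S',S)=0$ for $n>2m$.
\end{proof}

\subsection{Finite generation}

\begin{lemma}\label{FgB}
The modules $\Ext_B^*(\one,U)$, $U\in\cC$, are all finitely generated over one finitely generated graded subalgebra of $\sH$.
\end{lemma}

\begin{proof}
The objects $\Tor_i(\one)$ lie in the fusion subcategory generated by $V$, so we may assume that $V$ generates $\cC$. Let $\cP\subset\cZ$ consist of the direct summands of sums of tensor products of simple objects. Call $\varphi:M\to M'$ in $\cP$ \emph{negligible} if the corresponding map $\one\to M'\otimes M^*$ is not split injective. These morphisms form a tensor ideal.

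Define traces by means of the Drinfeld isomorphism $M\to M^{**}$. Then $\varphi$ is negligible if and only if $\operatorname{tr}(\varphi'\varphi)=0$ for all $\varphi':M'\to M$. Nilpotent endomorphisms have trace zero, because the Drinfeld isomorphism is natural on the abelian category $\cZ$. So every non-invertible map between indecomposables is negligible. As in \cite{EO18}, the quotient $\overline\cP$ is a semisimple rigid braided category.

For $M\in\cP$, let $\cS(M)$ be the quotient of $\Ext^*_\cZ(\one,M)$ by the images of all negligible morphisms into $M$. This is an additive functor on $\overline\cP$. The tensor product makes $\cS(\one)$ an algebra and $\cS(M)$ a module over it.

Let $\varphi:M\to L(U)$ be negligible and let $y\in\Ext^*_\cZ(\one,M)$. Then $\varphi y$ factors through the non-split map $\one\to L(U)\otimes M^*$. By Proposition \ref{Negligible} and \eqref{Adj}, its image in $\Ext_B^*(\one,U)$ is zero. So we get a map $\cS(L(U))\to\Ext_B^*(\one,U)$, which is onto by the proof of Lemma \ref{Cells}. It remains to show that $\cS(\one)$ is a finitely generated algebra and that $\cS(L)$ is a finitely generated module for simple $L$.

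A class in $\Ext^1_\cZ(L,L')$ is a map $\one\to L'\otimes L^*[1]$. Collect a basis of $E^1$ into one class $x\in\Ext^1_\cZ(\one,W)$ with $W\in\cP$. By Lemma \ref{Cells}, every element of $\Ext^n_\cZ(\one,L)$ has the form $\varphi\circ x^{\otimes n}$ with $\varphi:W^{\otimes n}\to L$. Decompose $W$ into indecomposables $M$. Let $W_0$ be the sum of those for which the component $x_M$ is non-zero in $\cS(M)$.

Each such $M$ is transparent in $\overline\cP$. Indeed, for $Y\in\cP$ let $h:M\to M\otimes Y\otimes Y^*$ correspond to $c_{Y,M}c_{M,Y}-\id$. The braiding is natural on the derived category, so $hx_M=0$. If $h$ were non-zero in $\overline\cP$, it would be split injective there, since $M$ is simple in $\overline\cP$. Then $\cS(h)$ would be injective, a contradiction.

So $W_0$ generates a semisimple symmetric tensor subcategory $\mathcal T$ of $\overline\cP$. The lengths of tensor powers in $\mathcal T$ grow at most exponentially, as they do in $\cZ$. By Deligne's theorem \cite{Del}, $\mathcal T$ is the category $\mathrm{Rep}(G,z)$ of representations of an affine supergroup $G$ on which an element $z$ acts by the parity. Since $x$ has odd degree, $x^{\otimes n}$ is alternating. Hence, for $L\in\mathcal T$, we have surjections
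\[
(L\otimes\Lambda)^G\longrightarrow\cS(L),\qquad\Lambda=\bigoplus_n\textstyle\bigwedge^nW_0^*,
\]
compatible with products up to sign. For the other simple $L$ we have $\cS(L)=0$. The algebra $\Lambda$ has finitely many generators which commute up to sign, so it is noetherian. As $\mathcal T$ is semisimple, there is a Reynolds operator. Hilbert's argument now shows that $\Lambda^G$ is a finitely generated algebra and that $(L\otimes\Lambda)^G$ is a finitely generated module.
\end{proof}

\begin{proposition}\label{Fg}
There are $\zeta_1,\dots,\zeta_p\in\sH$ of positive even degree such that $E$ is a finitely generated module over $\k[\zeta]=\k[\zeta_1,\dots,\zeta_p]$.
\end{proposition}

\begin{proof}
Take generators of positive degree for the algebras given by Lemma \ref{FgB} and its dual. Let the $\zeta_i$ be the squares of their bihomogeneous components. Every $B$-module has a finite filtration with trivial quotients, and $\Ext_B^*(U',U)=\Ext^*_B(\one,U\otimes U'^*)$. So each $\Ext_\cZ^*(M,\nabla(U))$ is finitely generated over $\k[\zeta]$. Dually, so is each $\Ext^*_\cZ(\Delta(U),M)$.

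Let $L$ and $L'$ be simple, and put
\[
X=\operatorname{cone}(\zeta_1)\otimes\dots\otimes\operatorname{cone}(\zeta_p)\otimes L\in D^b(\cO).
\]
Each $\zeta_i^2$ acts on $X$ by zero. So $\Ext^*_\cZ(X,\nabla(U))$ is finite dimensional for every $U$. In \eqref{Tower} we get $T_d=0$, and hence $X_d=0$, for $d\gg0$. Thus $X$ is a finite iterated extension of shifts of modules $\Delta(U)$, and $\Ext^*_\cZ(X,L')$ is finitely generated over $\k[\zeta]$.

For any $Y\in D^b(\cO)$, the cokernel of $\zeta_i$ on $\Ext_\cZ^*(Y,L')$ embeds, up to a shift, in $\Ext^*_\cZ(\operatorname{cone}(\zeta_i)\otimes Y,L')$. If the latter is finitely generated, then so is $\Ext_\cZ^*(Y,L')$, by the graded Nakayama lemma. We remove the cones one by one and reach $\Ext^*_\cZ(L,L')$.
\end{proof}

\subsection{The cohomology in odd degrees}

\begin{proof}[Proof of Theorem \ref{MainCat}(1) and (2)]
Proposition \ref{Fg} and induction on the length show that $\cZ$ has finitely generated cohomology. It also shows that $E$ is noetherian. By Lemma \ref{Gldim}, every finitely generated graded $E$-module has a finite resolution by finitely generated projectives. So its endomorphisms have a Hattori-Stallings trace in $E/[E,E]$, and this trace is additive in exact sequences.

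Let $y\in\sH\subset E$ have odd degree. Then $y^2=0$. Following \cite{Len}, consider left multiplication by $y$ on the right module $E$. Its trace is the class of $y$, and it is zero on $yE$ and on $E/yE$. Hence
\[
y=\sum_i(f_ig_i-g_if_i),
\]
where $f_i$ and $g_i$ are homogeneous and $\deg f_i+\deg g_i$ is odd.

The categorical trace, defined with the Drinfeld isomorphism, gives maps $\Ext^*_\cZ(L,L)\to\sH$. Extend them by zero to a map $\operatorname{tr}:E\to\sH$. It is the identity on $\sH$, and naturality gives
$\operatorname{tr}(fg)=(-1)^{\deg f\deg g}\operatorname{tr}(gf)$.
Each product $\deg f_i\deg g_i$ is even. Therefore $y=\operatorname{tr}(y)=0$, which proves (1).

By Lemma \ref{Cells} and \eqref{Adj},
\[
\dim\sH^n=\sum_{i+j=n}\dim\Hom_\cC\big(\Tor_i(\one),\Cot^j(\one)\big).
\]
So (2) follows from (1).
\end{proof}

\subsection{Connected Hopf algebras and liftings}\label{SecHopf}
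For $(i,j)=(2,1)$, Theorem \ref{MainCat}(2) says that the generators and the minimal relations of a finite Nichols algebra have no common simple summand. This is the type of condition used for rigidity in \cite{AKM}.

\begin{proof}[Proof of Theorem \ref{MainCat}(3)]
Let $R$ be a connected Hopf algebra in $\cC$ with primitive part $V$. Assume first that $V$ generates $R$. The graded Hopf algebra associated with the filtration by products of $V$ maps onto $B=\NB(V)$. So $B$ is finite. Write $B=T(V)/\mathcal J$, and let $f:T(V)\to R$ be the natural map.

Suppose that $f(\mathcal J_n)\neq0$, with $n$ minimal. Since $\mathcal J$ is a graded coideal, $f(\mathcal J_n)$ is primitive. Also $f$ kills $(V\mathcal J+\mathcal JV)_n$. We obtain a non-zero morphism
\[
\Tor_2^B(\one,\one)_n=\mathcal J_n/(V\mathcal J+\mathcal JV)_n\longrightarrow V=\Cot^1_B(\one,\one),
\]
contradicting (2). So $f$ induces a surjection $B\to R$. It is injective on the primitives, hence bijective.

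In general, let $\gr R$ be associated with the coradical filtration. As a Hopf algebra in $\cC^{\mathrm{op}}$, it is generated by its degree one part. By the first case it is the Nichols algebra of its primitives in $\cC^{\mathrm{op}}$. So these meet the decomposables trivially and lie in degree one. This means that $\gr R$ is generated in degree one in $\cC$. Then $V$ generates $R$, and the first case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainHopf}]
The category $\cC=\YD H$ is a braided fusion category. So (1) follows from Theorem \ref{MainCat}(3), applied to the diagram. Put $B=\NB(V)$.

For (2) we use \cite[Theorem 5.6]{AAM}. It states that if the third Hochschild cohomology of the diagram of $\cA$, taken in $\YD H$ with coefficients in $\k$, vanishes, then $\cA$ is gauge equivalent to $R\#H$ for a connected bialgebra $R$ in $\YD H$ whose associated graded is the diagram. This cohomology group is $\Hom_\cC(\Tor_3^B(\one,\one),\one)$. It vanishes by Theorem \ref{MainCat}(2) with $(i,j)=(3,0)$. Moreover $R\simeq B$ by Theorem \ref{MainCat}(3). A gauge transformation between two ordinary Hopf algebras is a $2$-cocycle, so (2) holds.

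By (2), the finite dimensional $D(\cA)$-modules form a tensor category equivalent to $\YD{B\#H}\simeq\cZ$. So Theorem \ref{MainCat}(1) gives (3) for $D=D(\cA)$. The algebra $D$ is free over $\cA$. Hence, for every finite dimensional $\cA$-module $M$,
\[
\Ext_\cA^*(\k,M)=\Ext_D^*(\k,\Hom_\cA(D,M))
\]
is finitely generated over $\Ext^*_D(\k,\k)$, which acts through $\Ext^*_\cA(\k,\k)$. This gives (3) for $\cA$, and the same argument applies to $\cA^*$.
\end{proof}

\begin{corollary}
In each dimension there are, up to $2$-cocycle deformation, only finitely many Hopf algebras whose coradical is a Hopf subalgebra.
\end{corollary}

\begin{proof}
There are finitely many semisimple $H$ of bounded dimension \cite{St}. Each has finitely many Yetter-Drinfeld modules of bounded dimension.
\end{proof}

\begin{corollary}\label{Pointed}
Every pointed finite tensor category over $\k$ is tensor generated by objects of length at most two.
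\end{corollary}

\begin{proof}
The category consists of the comodules over a finite dimensional pointed coquasi-Hopf algebra, with coradical $(\k G,\omega)$. The diagram of this coquasi-Hopf algebra is a connected coradically graded Hopf algebra in the braided fusion category of $\omega$-twisted Yetter-Drinfeld modules; see \cite{HLYY}. By Theorem \ref{MainCat}(3) it is generated in degree one. So the coquasi-Hopf algebra is generated by group-like and skew-primitive elements. These are matrix coefficients of comodules of length at most two.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{KS}}\label{AppKS}
We first recall the case of one colour. By \cite[Theorem 1.3]{KS3}, perverse sheaves on $\Sym^n(\mathbb C)$, constructible for the stratification by multiplicities, are equivalent to diagrams indexed by the compositions $(n_1,\dots,n_p)$ of $n$. The arrows are products, coproducts and braidings, subject to the relations valid in all graded bialgebras.

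The two functors are explicit \cite[Theorem 2.6]{KS2}. The entry $(n_1,\dots,n_p)$ of a perverse sheaf is the stalk, at a divisor $\sum n_jx_j$, of its local cohomology along a stratum defined by the imaginary parts of the points. The sheaf of a diagram is a Cousin complex of cellular sheaves. For a bialgebra $A$, its stalk at the origin is the bar complex. For a Nichols algebra it is the intersection complex of the braid local system \cite[Section 3.3]{KS1}.

Now let $A$ be $\mathbb N^I$-graded, let $n=|\gamma|$, and let $\pi:X_\gamma\to\Sym^n(\mathbb C)$ be the finite map that forgets the colours. Take the summand of degree $\gamma$ of the Cousin complex. At $x=\sum n_jx_j$, the stalk of each term is a sum of tensor products of components of $A$, and each factor is attached to one of the points $x_j$. The total degrees $\beta_j\in\mathbb N^I$ attached to the $x_j$ specify a point of $\pi^{-1}(x)$. So the stalk is graded by $\pi^{-1}(x)$.

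The differentials and the generalization maps are built from products, coproducts and braidings. They preserve the total degree attached to a small disc around each $x_j$. Hence the Cousin complex is a complex of modules over the sheaf of algebras $\pi_*\k$. As $\pi$ is finite, $\pi_*$ is an equivalence from sheaves on $X_\gamma$ to such modules. We define $\cF_\gamma(A)$ to be the corresponding complex.

The map $\pi$ is a covering over each stratum, and $\pi_*$ is conservative and commutes with both kinds of restriction to strata. So $\cF_\gamma(A)$ is constructible and perverse. On perverse sheaves $\pi_*$ is exact and faithful, which gives (1) and (4). Part (3) holds since $\pi^{-1}(0)=\{0\}$.

For (2), recall that each entry of the diagram of a perverse sheaf depends only on its germ at one point $x$. For a direct image under $\pi$, the entry is therefore a direct sum over $\pi^{-1}(x)$, and morphisms on $X_\gamma$ preserve this decomposition. For $\cF_\gamma(A)$ it is, by construction, the decomposition into the $A_{\beta_1}\otimes\dots\otimes A_{\beta_p}$. \qed

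\subsection{Proof of Lemma \ref{Hodge}}\label{AppHodge}
We treat each simple object of $\cC$ separately, so that all sheaves are ordinary perverse sheaves on $X=X_\gamma$. Let $\cL$ be the local system of $W_1$, and let $\mathcal I=\mathcal I_1$ be its intersection complex. Put $g=\prod(z-u)$, where $u$ is the point of the colour of $U_k$, and $z$ runs over the points whose colours act with the factor $1+s$. If $g=1$, then $\Psi=0$. Otherwise $g(0)=0$. Let $j$ be the inclusion of $\{g\ne0\}$.

Regard $J_a$ as a local system on $\mathbb C^\times$ with monodromy $1+s$. By Proposition \ref{KS}(4), $\mathcal I_a$ is the image of
\[
j_!(j^*\mathcal I\otimes g^*J_a)\longrightarrow j_*(j^*\mathcal I\otimes g^*J_a).
\]
By \cite{Bei}, in the limit over $a$ this map is injective, and its cokernel is the sheaf of unipotent nearby cycles of $\mathcal I$ along $g$. As in Remark \ref{Kernels}, it follows that $\Psi$ is this sheaf. The logarithm $N$ of the monodromy is $s$ times a unit, so $\Psi^i=\ker N\cap\im N^{i-1}$.

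Godfard proved that the pure braid local systems of a braided fusion category underlie polarizable variations of Hodge structure over a CM field \cite{Go1,Go2}. Their local monodromies have finite order. We twist by a character of finite order and pass to a finite quotient of the configuration space. So $\cL$, regarded as a real local system, is a direct summand of a polarizable real variation with quasi-unipotent local monodromy.

Both assertions of the lemma pass to direct summands of $\cL$. They can be checked on the underlying real sheaves, because a real retraction can be averaged to a complex linear one. So we may assume that $\mathcal I$ underlies a polarized real Hodge module of some weight $w$. We use the following facts from Saito's theory \cite[Section 5]{Sa1}, \cite[Sections 2 and 4]{Sa2}.
\begin{enumerate}
\item[(S1)] The perverse sheaf of a polarizable pure Hodge module is semisimple. A polarization restricts to a polarization of each Hodge submodule.
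\item[(S2)] $\Psi$ is a mixed Hodge module, whose weight filtration is the monodromy filtration of $N$ centered at $w-1$. There is an exact sequence of mixed Hodge modules $0\to\ker N\to j_!j^*\mathcal I\to\mathcal I\to0$.
\item[(S3)] The polarization identifies $\Psi$ with its Verdier dual $\mathbb D\Psi$, and $N$ is skew-adjoint. The induced pairing polarizes the primitive part of weight $w-1$, which is $\Psi^1/\Psi^2$.
\item[(S4)] If $\mathcal Q$ has weights $\leq v$, then $H^n(\mathcal Q)_0$ has weights $\leq v+n$. If $\mathcal Q$ has weights $\geq v$, then $H^n(X,\mathcal Q)$ has weights $\geq v+n$.
\item[(S5)] For mixed Hodge modules $\mathcal Q$ and $\mathcal Q'$, the space $\Hom(\mathcal Q,\mathcal Q')$ of morphisms of perverse sheaves has a mixed Hodge structure. By adjunction, the evaluation $\Hom(\mathcal Q,\mathcal Q')\otimes\mathcal Q\to\mathcal Q'$ is a morphism of mixed Hodge modules.
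\end{enumerate}

(1) By (S2), $\Psi^i$ is the part of weight $\leq w-i$ of $j_!j^*\mathcal I$. So $\Psi^i/\Psi^{i+1}$ is pure, hence semisimple. The quotient $\mathcal Q=j_!j^*\mathcal I/\Psi^i$ has weights $\geq w-i+1$. The stalk of $j_!j^*\mathcal I$ at the origin is zero. Dilations preserve the strata and contract $X$ to the origin. Therefore
\[
H^n(\Psi^i)_0\simeq H^{n-1}(\mathcal Q)_0\simeq H^{n-1}(X,\mathcal Q)
\]
has weights $\geq w-i+n$. But $H^n(\Psi^{i+1})_0$ has weights $\leq w-i+n-1$. So the map between them is zero.

(2) Let $\mathcal K$ be the socle of the perverse sheaf $\Psi^1$. It is the image of the evaluation map from $\Hom(\gr^W\Psi^1,\Psi^1)\otimes\gr^W\Psi^1$. By (S5) it is a mixed Hodge submodule. So $\mathcal K/(\mathcal K\cap\Psi^2)$ is a Hodge submodule of $\Psi^1/\Psi^2$. By (S1) and (S3), the composite
\[
\mathcal K\longrightarrow\Psi\simeq\mathbb D\Psi\longrightarrow\mathbb D\mathcal K
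\]
has kernel exactly $\mathcal K\cap\Psi^2$. The sheaf $\mathcal G$ embeds in $\Psi^1/\Psi^2$, so it is semisimple and lies in $\mathcal K$. Thus $\Psi\to\mathbb D\mathcal K$ is injective on $\mathcal G$. Since $\mathbb D\mathcal K$ is semisimple, we obtain a retraction of $\Psi$ onto $\mathcal G$. \qed

\begin{thebibliography}{99}

\bibitem{ADL} I.~\'Agoston, V.~Dlab and E.~Luk\'acs. Quasi-hereditary extension algebras. \emph{Algebr. Represent. Theory}, 6:97--117, 2003.

\bibitem{AAPW} N.~Andruskiewitsch, I.~Angiono, J.~Pevtsova and S.~Witherspoon. Cohomology rings of finite-dimensional pointed Hopf algebras over abelian groups. \emph{arXiv:2004.07149}.

\bibitem{AHV} N.~Andruskiewitsch, I.~Heckenberger and L.~Vendramin. Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups. \emph{arXiv:2411.02304}.

\bibitem{AS98} N.~Andruskiewitsch and H.-J.~Schneider. Lifting of quantum linear spaces and pointed Hopf algebras of order $p^3$. \emph{J. Algebra}, 209:658--691, 1998.

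\bibitem{AS02} N.~Andruskiewitsch and H.-J.~Schneider. Pointed Hopf algebras. In \emph{New directions in Hopf algebras}, MSRI Publ. 43, pages 1--68, 2002.

\bibitem{Ang} I.~Angiono. On Nichols algebras of diagonal type. \emph{J. Reine Angew. Math.}, 683:189--251, 2013.

\bibitem{AAM} I.~Angiono, A.~Ardizzoni and C.~Menini. Cohomology and coquasi-bialgebras in the category of Yetter-Drinfeld modules. \emph{arXiv:1509.04844}.

\bibitem{AGI} I.~Angiono and A.~Garc\'ia Iglesias. Liftings of Nichols algebras of diagonal type II: all liftings are cocycle deformations. \emph{Selecta Math. (N.S.)}, 25, 2019.

\bibitem{AG} I.~Angiono and O.~S.~Guti\'errez. Pointed Hopf algebras over non-abelian groups with decomposable braidings, II. \emph{arXiv:2612.06253}.

\bibitem{AKM} I.~Angiono, M.~Kochetov and M.~Mastnak. On rigidity of Nichols algebras. \emph{J. Pure Appl. Algebra}, 219:5539--5559, 2015.

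\bibitem{Bei} A.~Beilinson. How to glue perverse sheaves. In \emph{$K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289, pages 42--51, 1987.

\bibitem{BB} A.~Beilinson and J.~Bernstein. A proof of Jantzen conjectures. \emph{Adv. Soviet Math.}, 16(1):1--50, 1993.

\bibitem{Bes} Yu.~Bespalov. Crossed modules and quantum groups in braided categories. \emph{Appl. Categ. Structures}, 5:155--204, 1997.

\bibitem{BFS} R.~Bezrukavnikov, M.~Finkelberg and V.~Schechtman. \emph{Factorizable sheaves and quantum groups}. Lecture Notes in Math. 1691, 1998.

\bibitem{Del} P.~Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.}, 2:227--248, 2002.

\bibitem{DGNO} V.~Drinfeld, S.~Gelaki, D.~Nikshych and V.~Ostrik. On braided fusion categories I. \emph{Selecta Math. (N.S.)}, 16:1--119, 2010.

\bibitem{Et} P.~Etingof. On Vafa's theorem for tensor categories. \emph{Math. Res. Lett.}, 9:651--657, 2002.

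\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik. \emph{Tensor categories}. Math. Surveys Monogr. 205, 2015.

\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik. Weakly group-theoretical and solvable fusion categories. \emph{Adv. Math.}, 226:176--205, 2011.

\bibitem{EO04} P.~Etingof and V.~Ostrik. Finite tensor categories. \emph{Mosc. Math. J.}, 4:627--654, 2004.

\bibitem{EO18} P.~Etingof and V.~Ostrik. On semisimplification of tensor categories. \emph{arXiv:1801.04409}.

\bibitem{FGM} F.~Fantino, G.~Garc\'ia and M.~Mastnak. On finite-dimensional copointed Hopf algebras over dihedral groups. \emph{J. Pure Appl. Algebra}, 223:3611--3634, 2019.

\bibitem{Go1} P.~Godfard. Hodge structures on conformal blocks. \emph{arXiv:2406.07459}, second version.

\bibitem{Go2} P.~Godfard. Semisimplicity of conformal blocks. \emph{arXiv:2507.06318}.

\bibitem{HS} I.~Heckenberger and H.-J.~Schneider. Root systems and Weyl groupoids for Nichols algebras. \emph{Proc. Lond. Math. Soc. (3)}, 101:623--654, 2010.

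\bibitem{HLYY} H.-L.~Huang, G.~Liu, Y.~Yang and Y.~Ye. On the classification of finite quasi-quantum groups over abelian groups. \emph{arXiv:2403.04455}.

\bibitem{KS1} M.~Kapranov and V.~Schechtman. Shuffle algebras and perverse sheaves. \emph{arXiv:1904.09325}.

\bibitem{KS2} M.~Kapranov and V.~Schechtman. Parabolic induction and perverse sheaves on $\mathfrak h/W$. \emph{arXiv:2006.04285}.

\bibitem{KS3} M.~Kapranov and V.~Schechtman. PROBs and perverse sheaves I. Symmetric products. \emph{arXiv:2102.13321}.

\bibitem{Len} H.~Lenzing. Nilpotente Elemente in Ringen von endlicher globaler Dimension. \emph{Math. Z.}, 108:313--324, 1969.

\bibitem{Li} B.~Li. Reflections of Nichols algebras in braided monoidal categories. \emph{arXiv:2611.08900}.

\bibitem{Meir} E.~Meir. Geometric perspective on Nichols algebras. \emph{arXiv:1907.11490}.

\bibitem{Sa1} M.~Saito. Modules de Hodge polarisables. \emph{Publ. Res. Inst. Math. Sci.}, 24:849--995, 1988.

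\bibitem{Sa2} M.~Saito. Mixed Hodge modules. \emph{Publ. Res. Inst. Math. Sci.}, 26:221--333, 1990.

\bibitem{Shi19} Y.-X.~Shi. Finite-dimensional Hopf algebras over the Kac-Paljutkin algebra $H_8$. \emph{Rev. Un. Mat. Argentina}, 60:265--298, 2019.

\bibitem{Shi20} Y.-X.~Shi. Finite dimensional Nichols algebras over the Suzuki algebras I: simple Yetter-Drinfeld modules of $A_{N\,2n}^{\mu\lambda}$. \emph{arXiv:2011.14274}.

\bibitem{Spr} T.~A.~Springer. A purity result for fixed point varieties in flag manifolds. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 31:271--282, 1984.

\bibitem{St} D.~\c{S}tefan. The set of types of $n$-dimensional semisimple and cosemisimple Hopf algebras is finite. \emph{J. Algebra}, 193:571--580, 1997.

\end{thebibliography}
\end{document}
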